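\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fsu}{\mathfrak{su}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
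\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

\title{Compact homogeneous conformal manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine every essential, transitive, conformal action of a connected Lie group on a compact pseudo-Riemannian manifold of dimension at least three. The manifolds are all conformally flat, which proves the homogeneous Lichnerowicz conjecture in every signature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper finds the compact pseudo-Riemannian manifolds that carry a transitive essential group of conformal transformations, and finds the groups too; the answer is table~\ref{table}.
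A group is \emph{essential} if it preserves no metric in the conformal class.

\begin{theorem}\label{thm:main}
Suppose that a connected Lie group \(G\) acts effectively, transitively, conformally and essentially on a compact connected pseudo-Riemannian manifold \(M\) of dimension \(n\ge3\).
Then, up to the sign of the metric, \(M\) is conformally and equivariantly isomorphic to \(\tilde X/\Gamma\), and \(\fg=\fs\oplus\fz\), where
\begin{enumerate}
\item \(X\) and \(\fs\) come from a row of table~\ref{table}, and \(\tilde X\) is the universal cover of \(X\),
\item \(\Gamma\) is a discrete cocompact subgroup of the group \(\tilde C\) in that row,
\item \(\fz\) is a subalgebra of the Lie algebra of \(\tilde C\), fixed pointwise by \(\Ad\Gamma\).
\end{enumerate}
Every such choice occurs.
Each \(X\) is an open subset of a conformally flat space \(S^p\times S^q\), so \(M\) is conformally flat.
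\end{theorem}

Ferrand \cite{Ferrand} and Obata \cite{Obata} proved Lichnerowicz's conjecture that the round sphere is the only compact Riemannian manifold with an essential conformal group.
D'Ambra and Gromov \cite{DG} asked whether such a manifold in indefinite signature is at least conformally flat.
Frances \cite{Frances} gave counterexamples in all signatures \((p,q)\) with \(2\le p\le q\).
Belraouti, Deffaf, Raffed and Zeghib \cite{BDRZ1} took up the conjecture that flatness does hold when the group is transitive, and proved it when the noncompact part of a Levi subgroup of \(G\) is locally \(\SO(1,k)\).
Belraouti, Deffaf and Zeghib \cite{BDZ} proved it for semisimple \(G\).
The holomorphic analogue for complex semisimple \(G\) is in \cite{BDRZ2}.
Each of these theorems on transitive actions restricts the group.
To our knowledge, neither flatness for arbitrary \(G\) nor the list of all manifolds and groups was known.
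We do not use the earlier flatness theorems.
Theorem~\ref{thm:hol} removes the restriction on the group in the holomorphic case as well.

The method comes from McKay's classification of complex homogeneous surfaces \cite{McKay}.
He recovers the homogeneous spaces with a given germ from the discrete groups that commute with the action on the simply connected one, and he also shows that the affine group of the line has no cocompact lattice.
We combine these two observations: the fundamental group of \(M\) is a cocompact lattice in such a commuting group, so that group is unimodular, and this forces a large stabilizer.
The underlying normalizer fibration goes back to Tits \cite{Tits}.
Pulling the metric back to a line of quadratic forms on \(\fg\), fixing that line by a triangular group, and pairing root spaces are devices found in \cite{BN,BDRZ1,BDRZ2}.
The models themselves are familiar representations; the complex forms of our families II and III\(_2\) occur in \cite{BDRZ2}.
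We leave out surfaces, which are always conformally flat.

\section{Quotients of conformal actions}\label{sec:quotients}

Until section~\ref{sec:hol}, take \(M\) and \(G\) as in theorem~\ref{thm:main}, but replace \(G\) by its universal cover.
Write \(M=G/H\).
The Lie algebra \(\fh\) contains no nonzero ideal of \(\fg\).
Pull back a metric in the conformal class from \(\fg/\fh\) to get a symmetric bilinear form \(b\) on \(\fg\), with kernel \(\fh\).
Let \(N\subset G\) be the closed subgroup of elements whose adjoint action multiplies \(b\) by a constant.
It contains \(H\) and normalizes \(\fh\).
Its Lie algebra \(\fn\) has a character \(\delta\) with
\begin{equation}\label{eq:inv}
b([x,y],z)+b(y,[x,z])=\delta(x)\,b(y,z),\qquad x\in\fn,\quad y,z\in\fg.
\end{equation}
If \(\ad x\) is nilpotent then \(\delta(x)=0\).

\begin{lemma}\label{lem:unimodular}
Every element of \(N\) acts on \(\fn/\fh\) with determinant \(\pm1\).
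\end{lemma}
\begin{proof}
The Lie group \(N/H^0\) acts from the right on \(\tilde M=G/H^0\), commuting with \(G\).
It contains the deck group \(H/H^0\) as a discrete subgroup.
The quotient \(N/H\) is closed in \(M\), so is compact.
A Lie group with a discrete cocompact subgroup is unimodular \cite[chapter I]{Raghunathan}.
\end{proof}

Take a real vector space \(V\) with a quadratic form of signature \((p+1,q+1)\).
Its null rays form a manifold \(S^p\times S^q\).
Pulling back the quadratic form identifies the sections of the null cone with the metrics in a flat conformal class.
A \emph{model} is an open orbit \(X\subset S^p\times S^q\) of a connected noncompact simple Lie group \(S\) of isometries of \(V\).
Its \emph{centralizer} \(\tilde C\) is the group of conformal transformations of \(\tilde X\) commuting with the universal cover \(\tilde S\).

If an element of \(S\) stretches a vector on some ray in \(X\), then \(S\) preserves no section, so \(\tilde S\) is essential on \(\tilde X\) and on all of its quotients.
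When \(X\) is a whole component of \(S^p\times S^q\), an eigenvector of a hyperbolic element of \(S\) is such a vector.

\begin{lemma}\label{lem:quotients}
Let \(C\) be a group of diffeomorphisms of a model \(X\) commuting with \(S\).
Suppose that \(C\) is transitive on the points having the same stabilizer algebra as some chosen point.
Let \(C^+\subset C\) be the subgroup of conformal elements.
Then \(\tilde C\) consists of the lifts of elements of \(C^+\).
The conformal manifolds equivariantly covered by \(\tilde X\) are the \(\tilde X/\Gamma\) with \(\Gamma\subset\tilde C\) discrete.
If \(X/C^+\) is compact, then \(\tilde X/\Gamma\) is compact exactly when \(\Gamma\) is cocompact.
\end{lemma}
\begin{proof}
A diffeomorphism commuting with \(\tilde S\) is determined by the image of one point, and that image has the same stabilizer algebra.
Lifts of elements of \(C\) commute with the connected group \(\tilde S\) and reach all such images.
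Write \(\tilde X=\tilde S/K\).
Then \(\tilde C\) is a closed subgroup of \(N_{\tilde S}(K)/K\) acting from the right, so \(\tilde X\to\tilde X/\tilde C=X/C^+\) is a principal bundle.
Deck transformations of an equivariant conformal covering lie in \(\tilde C\).
\end{proof}

In each of our models, the stabilizer of the chosen point contains the nilradical of a parabolic subalgebra.
Any ray with the same stabilizer algebra therefore lies in the subspace \(V^0\subset V\) killed by that nilradical.
This is how we find \(C\).

\section{The grading}

Let \(\fr\) be the radical of \(\fg\), let \(\fj=[\fg,\fr]\), and let \(\fs\) be the sum of the noncompact simple ideals of a Levi subalgebra.
Pick a Cartan subspace \(\fa\subset\fs\) and a system of positive restricted roots.
Let \(\fu\) be the sum of the negative root spaces.
We also write \(\delta\) for the restriction of \(\delta\) to \(\fa\).

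\begin{lemma}\label{lem:fixed}
After moving the base point, \(\fa+\fu+\fj\subset\fn\).
The weight \(\delta\) is dominant and nonzero.
The root space \(\fs_\alpha\) lies in \(\fn\) if \(\langle\alpha,\delta\rangle\le0\), and meets \(\fn\) trivially otherwise.
\end{lemma}
\begin{proof}
The orbit of \([b]\) in the projectivization of \(\operatorname{Sym}^2\fg^*\) is an image of \(M\), so is compact.
The solvable algebra \(\fa+\fu+\fj\) acts with real eigenvalues.
Each orbit in projective space of a one-parameter group with real eigenvalues converges to a fixed point.
Apply this along a chain of subalgebras, each a codimension one ideal in the next, to find a point of our compact orbit fixed by all of \(\fa+\fu+\fj\).
Move the base point there.

Now \(\fu\) kills \(b\), and \(b\) has weight \(-\delta\).
For \(\alpha>0\), any nonzero \(e\in\fs_\alpha\) belongs to an \(\fsl_2\)-triple \((e,\alpha^\vee,f)\) with \(f\in\fu\).
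Hence \(\delta(\alpha^\vee)\ge0\), with equality exactly when \(e\) kills \(b\).
If \(e\cdot b\neq0\), it has a different weight from \(b\), so \(e\notin\fn\).

Suppose that \(\delta\) vanishes on \(\fa\).
The root spaces generate \(\fs\), so \(\fn\) contains the ideal \(\fs+\fj\).
The group \(G\) preserves a positive definite inner product on \(\fg/(\fs+\fj)\).
So \(H\) acts on \(\fg/\fn\) with determinants \(\pm1\), and by lemma~\ref{lem:unimodular} the same holds on \(\fg/\fh\).
Then \(H\) preserves \(b\), so \(G\) preserves a metric, a contradiction.
\end{proof}

\begin{lemma}\label{lem:split}
\(\fg=\fs\oplus\fz\), where \(\fz\) is the centralizer of \(\fs\).
\end{lemma}
\begin{proof}
Setting \(x=y=z\) in \eqref{eq:inv} gives \(\delta(x)b(x,x)=0\) on \(\fn\).
Since \(\delta\ne0\), we get \(b(\fn,\fn)=0\).
For \(w\in\fj\), \(x\in\fn\) and \(y\in\fg\), the bracket \([w,y]\) lies in \(\fj\subset\fn\), so
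\[
b([w,x],y)=-b(x,[w,y])=0.
\]
Thus \([\fn,\fj]\subset\fh\).

Let \(\fv=[\fs,\fr]\subset\fj\), the sum of the nontrivial irreducible \(\fs\)-submodules of \(\fr\).
A linear form on \(\fv\) killed by \(\fa+\fu\) is killed by \(\fs\), by the \(\fsl_2\) argument above, so is zero.
Therefore \(\fv=[\fa+\fu,\fv]\subset\fh\).
Since \(\fg=\fs+\fz+\fv\), and \(\fs+\fz\) normalizes \(\fv\), the subalgebra generated by \(\fv\) is an ideal of \(\fg\).
It lies in \(\fh\), so \(\fv=0\).
\end{proof}

Define \(Z\in\fa\) by \(\alpha(Z)=2\langle\alpha,\delta\rangle/\langle\delta,\delta\rangle\), so that \(\delta(Z)=2\).
A numerical subscript \(t\) denotes the \(t\)-eigenspace of \(\ad Z\).
So \(\fg_0=\fs_0\oplus\fz\), and \(\fg_t=\fs_t\) for \(t\ne0\).
Let \(F=\fg_0/\fh_0\).

\begin{lemma}\label{lem:grading}
\(\fh=\fh_0\oplus\bigoplus_{t<0}\fs_t\), and \(\fs_t=0\) for \(t>2\).
The form \(b\) pairs \(F\) perfectly with \(\fs_2\).
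\end{lemma}
\begin{proof}
By lemmas~\ref{lem:fixed} and~\ref{lem:split}, \(\fn\) contains every \(\fg_t\) with \(t<0\), and \(Z\) has no positive eigenvalue on \(\fn\).
By lemma~\ref{lem:unimodular}, \(Z\) has trace zero on \(\fn/\fh\).
So every \(\fg_t\) with \(t<0\) lies in \(\fh\).
By \eqref{eq:inv}, two weight spaces of \(\fa\) are \(b\)-orthogonal unless their weights add up to \(\delta\).
In particular \(\fg_t\) pairs only with \(\fg_{2-t}\), and the remaining claims follow.
\end{proof}

\section{Division into families}

Each noncompact simple ideal \(\fk\) of \(\fs_0\) is generated by root spaces, so lies in \(\fn\) and normalizes \(\fh\).
Hence
\begin{equation}\label{eq:alt}
\text{either \(\fk\subset\fh\), or \(\fk\) embeds in \(F\).}
\end{equation}
The \(\fk\)-modules \(F\) and \(\fs_2\) are dual.
If \(\fk\) commutes with \(\fs_2\), it acts trivially on \(F\), and so \(\fk=[\fk,\fk]\subset\fh\).

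\begin{lemma}\label{lem:root}
Suppose that \(\fs_2\neq0\).
Then \(\fs\) is simple, \(\delta\) is a restricted root with coroot \(Z\), and \(\fs=\fs_{-2}\oplus\fs_{-1}\oplus\dots\oplus\fs_2\).
The restriction of \(b\) to \(\fs\) is determined by its values on \(\fs_0\times\fs_2\).
\end{lemma}
\begin{proof}
If \(F\) has a nonzero weight, then by \eqref{eq:alt} it contains a noncompact simple ideal of \(\fs_0\), and so also has the weight zero.
Since \(F\ne0\), zero is in any case a weight of \(F\).
So \(\delta\) is a weight of \(\fs_2\), that is, a root.
Any simple ideal of \(\fs\) other than the one containing \(Z\) lies in \(\fs_0\) and commutes with \(\fs_2\).
It would lie in \(\fh\), so there is none.

Since \(Z\) belongs to an \(\fsl_2\)-triple, \([\fs_{-1},\fs_2]=\fs_1\).
So the following case of \eqref{eq:inv} determines \(b\) on \(\fs_1\times\fs_1\):
\begin{equation}\label{eq:middle}
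b([f,x],y)=-b(x,[f,y]),\qquad f\in\fs_{-1},\ x\in\fs_2,\ y\in\fs_1.\qedhere
\end{equation}
\end{proof}

We use the list of compact connected groups acting orthogonally, effectively and transitively on a sphere \cite{MS,Borel}: \(\SO(m)\), \(\Un(k)\), \(\SU(k)\), \(\Symp(k)\), \(\Symp(k)\Un(1)\), \(\Symp(k)\Symp(1)\) in their standard representations, \(G_2\) on \(\R^7\), \(\Spin(7)\) on \(\R^8\) and \(\Spin(9)\) on \(\R^{16}\).

\begin{lemma}\label{lem:threeform}
Let \(\omega\ne0\) be a 3-form on Euclidean \(\R^m\).
Suppose that every element of
\[
\fk=\{\xi\in\Lambda^2\R^m=\fso(m):\omega(\xi,\cdot)=0\}
\]
preserves \(\omega\).
Then either \(m=3\) and \(\fk=0\), or \(m=7\), \(\fk=\fg_2\) and \(\omega\) is a multiple of the \(G_2\)-invariant 3-form.
\end{lemma}
\begin{proof}
The case \(m=3\) is clear, so take \(m>3\).
The orthogonal complement of \(\fk\) consists of the contractions \(\iota_v\omega\).
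Suppose that one of them is \(\iota_v\omega=x\wedge y\ne0\).
Then \(v\) is perpendicular to \(x\) and \(y\).
Pick \(u\ne0\) perpendicular to all three.
Then \(v\wedge u\in\fk\), so the half turn in the plane of \(v\) and \(u\) preserves \(\omega\).
It fixes \(x\wedge y\) and reverses \(v\), a contradiction.

So no nonzero \(x\wedge y\) is orthogonal to \(\fk\); that is, \(\fk x=x^\perp\) for every \(x\ne0\).
The identity component of the stabilizer of \(\omega\) is therefore transitive on the sphere.
It does not contain \(-1\), it is not \(\SO(m)\), and its dimension is at least \(\dim\fk\ge m(m-3)/2\).
The first two facts leave only \(G_2\) and \(\SU(k)\) with \(k\ge3\) odd.
The third excludes \(\SU(k)\) and gives \(\fk=\fg_2\).
\end{proof}

When \(\fs\) is simple, let \(\theta\) be its highest restricted root and \(m\) the multiplicity of \(\theta\).
Suppose that \(\delta=\theta\).
Then \(\fs_2=\fs_\theta\), and \(\fs_{\pm2}\) generate a copy of \(\fso(1,m+1)\).
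Identify \(\fs_2\) and \(\fs_{-2}\) with \(\R^m\) so that
\[
[f,x]=c\,\langle f,x\rangle Z+f\wedge x\in\R Z\oplus\fso(m),\qquad f\in\fs_{-2},\ x\in\fs_2,
\]
for a constant \(c\neq0\).
This \(\fso(m)\) is an ideal of \(\fg_0\).

\begin{lemma}\label{lem:137}
If \(\delta=\theta\), then \(Z\in\fh\) and \(m\) is \(1\), \(3\) or \(7\).
If \(m>1\), then \(\fg=\fs+\fh\), and \(\omega(f,x,y)=b(f\wedge x,y)\) is one of the 3-forms in lemma~\ref{lem:threeform}.
\end{lemma}
\begin{proof}
Equation~\eqref{eq:inv} gives \(b([f,x],x)=0\) for \(f\in\fs_{-2}\) and \(x\in\fs_2\).
Taking \(f=x\) in \(\R^m\) gives \(b(Z,\fs_2)=0\), so \(Z\in\fh\).
The same equation then shows that \(\omega\) is alternating.
By lemma~\ref{lem:grading}, \(\fh\cap\fso(m)\) is the set of \(\xi\) with \(\omega(\xi,\cdot)=0\).
By \eqref{eq:inv}, such a \(\xi\) multiplies \(\omega\) by a real number; being skew, it kills \(\omega\).

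Let \(m>1\).
If \(\omega=0\), the ideal \(\fso(m)\) of \(\fg_0\) lies in \(\fh\), so acts trivially on \(F\), and so acts by scalars on \(\fs_2\), which is absurd.
So lemma~\ref{lem:threeform} applies.
In both of its cases \(\fh\cap\fso(m)\) has codimension \(m=\dim F\), so \(\fso(m)\) maps onto \(F\).
\end{proof}

Our actions thus fall into five families.
\begin{center}
\begin{tabular}{@{}rl@{}}
I & \(\fs_2=0\)\\
II & \(\fs_2\ne0\) and \(\delta\neq\theta\)\\
III & \(\delta=\theta\) and \(m=1\)\\
IV & \(\delta=\theta\) and \(m=3\)\\
V & \(\delta=\theta\) and \(m=7\).
\end{tabular}
\end{center}

\section{I: the real quadrics}

\subsection{Definition}

Let \(X\) be a component of the space of null rays of \(V\), where
\begin{itemize}
\item[(I\(_1\))] \(\fs=\fso(p+1,q+1)\) and \(V=\R^{p+1,q+1}\), with \(0\le p\le q\) and \(p+q\ge3\), or
\item[(I\(_2\))] \(\fs\) is the split form \(\fg_{2(2)}\) and \(V=\R^{3,4}\), or
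\item[(I\(_3\))] \(\fs=\fso(3,4)\) and \(V=\R^{4,4}\) is the spin representation.
\end{itemize}
The complexified group is transitive on the complex quadric, so the real orbits are open and \(X\) is an orbit.

\subsection{Equivalent actions}

\begin{lemma}\label{lem:I}
In family I, \(\fz=0\), and \((\fg,\fh,b)\) comes from one of these models, up to scaling \(b\).
\end{lemma}
\begin{proof}
Since \(F=0\), the subalgebra \(\fh\) contains \(\fg_0\).
So \(\fz=0\) and \(\fh\) is parabolic.
Complexify, and choose a Cartan subalgebra and positive roots so that \(\fh_\CC\) contains the Cartan subalgebra and the negative root spaces.
Call a simple root \(\alpha\) \emph{marked} if \(e_\alpha\notin\fh_\CC\).
Every simple ideal has a marked root.

For \(\alpha\) marked and \(f\) a negative root vector, \([f,e_\alpha]\in\fh_\CC\).
So the nonzero linear form \(b(e_\alpha,\cdot)\) vanishes on \([f,\fg_\CC]\).
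These subspaces span all weight spaces except those of the highest roots of the simple ideals.
Hence \(\delta=\alpha+\hat\theta\) for one such highest root \(\hat\theta\).
So \(\delta\) has a nonzero component in every simple ideal, and there are at most two of them.
If there are two, then \(\delta=\alpha+\hat\theta'=\alpha'+\hat\theta\), so both have rank one and \(n=2\).
Therefore \(\fg_\CC\) is simple, and \(\alpha=\delta-\hat\theta\) is the only marked root.

As \(\delta\) is a character of \(\fh_\CC\), the weight \(\alpha+\hat\theta\) is orthogonal to every other simple root.
In the extended Dynkin diagram, this says that \(\alpha\) and the added node are joined to the other nodes in the same way.
Apart from \(A_1\) and \(A_2\), which give \(n\le2\), the solutions up to isomorphism are, in Bourbaki's numbering,
\[
(B_r,\alpha_1),\ r\ge2,\qquad (D_r,\alpha_1),\ r\ge3,\qquad (G_2,\alpha_1),\qquad (B_3,\alpha_3).
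\]
Each flag manifold is a quadric.
The vector \(e_{\hat\theta}\) generates \(\fg_\CC\) under the negative root vectors, so \(b\) is determined by the number \(b(e_{\hat\theta},e_\alpha)\).
Hence \(b\) gives the usual conformal structure of the quadric.

Conjugation in \(\fg_\CC\) induces an antiholomorphic involution of the quadric with a fixed point.
It extends to the ambient projective space where, having a fixed point, it comes from a real form \(V\).
So \(\fg\subset\fso(V)\), and \(\fh\) is the stabilizer of a real null line.
The first two solutions give I\(_1\).
The only noncompact real form of \(G_2\) is split.
The only real form of \(B_3\) with \(\alpha_3\) white in its Satake diagram is split.
\end{proof}

\subsection{Quotient spaces}

Here \(V^0\) is a line, so \(C=\{\pm1\}\), or \(C=1\) if \(p=0\).
The compact quotients are the finite covers of the projective quadric \((S^p\times S^q)/\pm1\).
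The centralizer is the fundamental group of that quadric: trivial for \(p=0\), infinite cyclic for \(p=1\), and of order two for \(p\ge2\).

\section{II: isotropic pairs in a symplectic space}

\subsection{Definition}

Let \(\Omega\) be the symplectic form on \(\R^{2k}\), \(k\ge2\).
Take \(S=\Symp(2k,\R)\) and \(V=\R^{2k}\oplus\R^{2k}\), with quadratic form \((x,y)\mapsto\Omega(x,y)\).
Let \(X\) be the set of rays through null pairs \((x,y)\) with \(x\) and \(y\) linearly independent.
By Witt's theorem \(S\) is transitive on such pairs, so \(X\) is a model and \(S\) is essential.

\subsection{Equivalent actions}

\begin{lemma}\label{lem:II}
In family II, \(\fg=\fs=\fsp(2k,\R)\) with \(k\ge2\), and \(b\) is unique up to scale.
\end{lemma}
\begin{proof}
Since \(\theta(Z)\ge\delta(Z)=2\), the root \(\theta\) is a weight of \(\fs_2\).
So \(\delta-\theta\ne0\) is a weight of \(F\), and some noncompact simple ideal \(\fk\) of \(\fs_0\) embeds in \(F\).
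By duality, \(\fs_2\) contains the adjoint representation of \(\fk\).

Suppose that \(\fs_\CC\) is simple, and order its roots so that \(Z\) is dominant.
The top piece \((\fs_2)_\CC\) is an irreducible \((\fs_0)_\CC\)-module, whose highest weight is the highest root \(\hat\theta\).
So it is a tensor product \(U\otimes W\), with \(U\) irreducible for \(\fk_\CC\) and \(W\) irreducible for the complementary ideal.
Hence \(\fk_\CC\) is simple and \(U\) is its adjoint representation.
The weights of \(U\otimes W\) are roots, so have multiplicity one; therefore \(\fk_\CC\) has rank one.
Its positive root \(\alpha\) is a simple root of \(\fs_\CC\), and \(\hat\theta(\alpha^\vee)=2\).
This happens only in type \(C_k\), with \(\alpha=\alpha_1\).
That node is black in the Satake diagrams of the nonsplit real forms, which would make \(\fk\) compact.

So \(\fs=\fsp(2k,\R)\), \(\delta\) is the dominant short root, \(\fs_2=\operatorname{Sym}^2\R^2\), and \(F=\fk=\fsl(2,\R)\).
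Then \(\fh_0\) is a \(\fk\)-invariant complement to \(\fk\) in \(\fg_0\), so it is the centralizer of \(\fk\).
It contains \(\fz\), so \(\fz=0\).
The \(\fk\)-invariant pairing of \(F\) with \(\fs_2\) is unique up to scale, and it determines \(b\) by lemma~\ref{lem:root}.

Suppose instead that \(\fs\) is a complex Lie algebra.
The same argument, applied to \(\fs\) in place of \(\fs_\CC\), gives \(\fs=\fsp(2k,\CC)\) and \(F=\fk\), with \(\fh_0\) the centralizer of \(\fk\) in \(\fg_0\).
Then \(iZ\in\fh_0\) acts trivially on \(F\), but does not act by a real scalar on \(\fs_2\), contradicting \eqref{eq:inv}.
\end{proof}

\subsection{Quotient spaces}

If \(\Pi\) is the plane spanned by \(x\) and \(y\), then \(V^0=\Pi\oplus\Pi\).
So \(C=\GL(2,\R)/\R_{>0}\), acting by change of basis.
A matrix scales the quadratic form by its determinant, so \(C^+=\SL(2,\R)\).
The quotient \(X/C^+\) is the compact manifold of oriented isotropic planes.

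The model retracts to \(\Un(k)/\Un(k-2)\), which is simply connected for \(k\ge3\).
For \(k=2\) its fundamental group is \(\ZZ\), and the loop \(\SO(2)\subset\Un(2)\) is contractible.
So \(\tilde C=\SL(2,\R)\) for \(k\ge3\), and \(\tilde C=\SL(2,\R)\times\ZZ\) for \(k=2\).

\section{III: unitary and special linear groups}

\subsection{Definition}

For III\(_1\), take \(S=\SU(k,l)\) and \(V=\CC^{k,l}\), with \(1\le k\le l\) and \(l\ge2\).
Let \(X=S^{2k-1}\times S^{2l-1}\) be the space of all null rays.
A maximal compact subgroup of \(S\) is already transitive.

For III\(_2\), take \(S=\SL(k,\R)\) with \(k\ge3\), and \(V=\R^k\oplus\R^{k*}\) with quadratic form \((x,\xi)\mapsto\xi(x)\).
Let \(X\) be the set of rays through null pairs with \(x\ne0\) and \(\xi\ne0\).
The group is transitive on such pairs, so it is essential.

\subsection{Equivalent actions}

\begin{lemma}\label{lem:III}
In family III, \(\fg=\fs+\fh\), the algebra \(\fs\) is one of those above, and \(b|_\fs\) is unique up to scale.
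\end{lemma}
\begin{proof}
Let \(x\) span \(\fs_2\), and let \(\lambda=b(x,\cdot)|_{\fs_0}\).
Since \(n\ge3\), we have \(\fs_1\ne0\), and \(b\) is nondegenerate on \(\fs_1\).
So \(\lambda\ne0\) by \eqref{eq:middle}, and \(\fg=\fs+\fh\).

Each simple ideal of \(\fs_0\) meets \(\fh\) in a subalgebra of codimension at most one.
It then lies in \(\fh\): by \eqref{eq:alt} if it is noncompact, and because it has no codimension one subalgebra if it is compact.
So \(\lambda\) vanishes on \([\fs_0,\fs_0]\), and on \(Z\) by lemma~\ref{lem:137}.
The center of \(\fs_0\) therefore has dimension at least two.

Since \(m=1\), the algebra \(\fs_\CC\) is simple and \(Z\) is the coroot of its highest root.
The dimension of the center of \(\fs_0\) is the number of simple roots not orthogonal to the highest root.
This number is two in type \(A_r\), \(r\ge2\), and is one otherwise.
So \(\fs\) has type \(A_r\), and \(\lambda\) is unique up to scale.
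The quaternionic real forms have \(m=4\), which leaves those above.
Apply lemma~\ref{lem:root}.
\end{proof}

\subsection{Quotient spaces}

In III\(_1\), \(V^0\) is a complex line and \(C=C^+=\Un(1)\).
For \(k\ge2\) the model is simply connected.
For \(k=1\) an orbit of \(\Un(1)\) generates its fundamental group, so \(\tilde C=\R\).
The compact quotients are then those of \(\R\times S^{2l-1}\) by \((t,z)\mapsto(t+\tau,e^{i\tau}z)\), for any \(\tau>0\).

In III\(_2\), \(V^0=\R x\oplus\R\xi\), so \(C\) rescales \(x\) and \(\xi\) independently.
Its conformal elements are the maps \((x,\xi)\mapsto(cx,\xi/c)\) with \(c\in\R^\times\).
The model is the product of \(\R\) with the manifold of orthonormal 2-frames in \(\R^k\), and \(X/C^+\) is compact.
For \(k\ge4\) it is simply connected, so \(\tilde C=\R^\times\).
For \(k=3\) the frames form \(\SO(3)\), and \(-1\) acts on them as multiplication by a half turn, so \(\tilde C=\R\times\ZZ/4\).

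\section{IV and V: quaternions and spinors}

\subsection{Definition}

For IV, take \(S=\Symp(k,l)\) and \(V=\HH^{k,l}\), with \(1\le k\le l\).
For V, take \(S=\Spin(1,8)\) and its spin representation \(V=\R^{8,8}\).
Let \(X\) be the space of all null rays.
The subgroup \(\Symp(k)\times\Symp(l)\) is transitive on \(S^{4k-1}\times S^{4l-1}\), and \(\Spin(8)\) is transitive on \(S^7\times S^7\).

\subsection{Equivalent actions}

\begin{lemma}\label{lem:IV}
In families IV and V, the algebra \(\fs\) is one of those above, and \(b|_\fs\) is unique up to scale and inner automorphism.
\end{lemma}
\begin{proof}
By the table of restricted roots \cite[chapter X, table VI]{Helgason}, \(m=3\) occurs only for \(\fsp(k,l)\), including \(\fsp(1,1)=\fso(1,4)\), and \(m=7\) only for \(\fso(1,8)\) and \(\mathfrak f_{4(-20)}\).

For \(\fso(1,4)\) and \(\fso(1,8)\), we have \(\fs_0=\R Z\oplus\fso(m)\).
So \(b|_\fs\) is determined by \(\omega\), which is unique up to scale and rotation.
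For \(\fsp(k,l)\), we have
\[
\fs_0=\R Z\oplus\fso(3)\oplus\fsp(k-1,l-1),
\]
and it is enough to show that the last summand lies in \(\fh\).
If \(k\ge2\), that summand is noncompact and commutes with \(\fs_2\), so it does.

There remain \(\fsp(1,l)\) with \(l\ge2\), and \(\mathfrak f_{4(-20)}\).
These have real rank one, so \(\fs_0=\R Z\oplus\fm\) with \(\fm\) compact.
Let \(\kappa\) be the Killing form, let \(\sigma\) be a Cartan involution with \(\sigma Z=-Z\), and give \(\fs\) the inner product \(-\kappa(x,\sigma y)\).
For \(x\in\fs_2\), define \(\mu(x)\in\fm\) and a skew operator \(J_x\) on \(\fs_1\) by
\[
\kappa(\mu(x),\cdot)=b(x,\cdot)\ \text{ on }\fs_0,\qquad J_xy=[x,\sigma y].
\]
The Jacobi identity gives \(J_xJ_{x'}=\ad[x,\sigma x']\) on \(\fs_1\).
So \(J_x^2\) is a negative scalar for \(x\ne0\).
For \(x\perp x'\), the operators \(J_x\) and \(J_{x'}\) anticommute, and these products span the image of \(\fso(m)\).
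Let \(B\) be the invertible symmetric operator representing \(b\) on \(\fs_1\).
Taking \(f\in\sigma\fs_1\) in \eqref{eq:middle} gives
\[
BJ_x=-\ad\mu(x)\quad\text{on }\fs_1.
\]
Both \(J_x\) and \(\ad\mu(x)\) are skew, so \(B\) commutes with every \(J_x\).

For \(\mathfrak f_{4(-20)}\), the space \(\fs_1=\R^8\) is irreducible under \(\fm=\fso(7)\), so \(B\) is a scalar.
Then \(J_x\) is a linear combination of products \(J_{x'}J_{x''}\).
But \(J_xJ_{x'}J_{x''}\) has trace zero, because it anticommutes with \(J_w\) for any \(w\) perpendicular to \(x,x',x''\).
So \(\tr J_x^2=0\), a contradiction.

For \(\fsp(1,l)\), the \(J_x\) are the multiplications by imaginary quaternions on \(\fs_1=\HH^{l-1}\).
Since \(\omega\) is a multiple of the volume form, the \(\fso(3)\) component of \(\mu(x)\) acts as \(aJ_x\) for a constant \(a\).
So the \(\fsp(l-1)\) component acts as \(-(B+a)J_x\).
This operator commutes with every \(J_{x'}\), and also anticommutes with \(J_{x'}\) for \(x'\perp x\), so it vanishes.
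As \(\fsp(l-1)\) acts faithfully, \(\mu(x)\in\fso(3)\), and so \(\fsp(l-1)\subset\fh\).
\end{proof}

\subsection{Quotient spaces}

Both models are compact and simply connected.
In IV, \(V^0\) is a quaternionic line, so \(\tilde C=\Symp(1)\), and \(\Gamma\) is any finite group of unit quaternions.
In V, \(V^0=\R^8\) is the spin representation of \(\fso(7)\).
The stabilizer of a ray in it contains a copy of \(\fg_2\), which fixes only one line of \(V^0\).
So \(\tilde C=\{\pm1\}\).

\section{Assembling the families}

We prove theorem~\ref{thm:main}.

\begin{proof}
By lemma~\ref{lem:quotients}, each choice in the theorem gives a compact manifold \(\tilde X/\Gamma\) on which \(\tilde S\) is transitive and essential.
The flows of \(\fz\) commute with \(\Gamma\), so they descend.
Each group \(\tilde C\) has a discrete cocompact subgroup, so each model belongs to one of our five families.

The models II to V do not belong to family I, because their stabilizers are not parabolic.
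Indeed, in II, III and IV the centralizer has positive dimension, while the only flag manifold of \(\fso(1,8)\) has dimension \(7\).
The algebras \(\fs\) in lemmas~\ref{lem:II}, \ref{lem:III} and~\ref{lem:IV} are pairwise nonisomorphic, and each carries only one possible form \(b|_\fs\), up to scale and automorphism.
So that form is the one coming from the model.

Now take any \(M\) and \(G\).
In every family we found \(\fg=\fs+\fh\).
The normal subgroup with Lie algebra \(\fs\) thus has open orbits, so is transitive.
Its stabilizer algebra is the kernel of \(b|_\fs\).
By lemma~\ref{lem:I} and the previous paragraph, \(\tilde M\) is equivariantly conformal to some \(\tilde X\), up to the sign of the metric.
Lemma~\ref{lem:quotients} gives \(M=\tilde X/\Gamma\).
The flows of \(\fz\) are conformal and commute with \(\fs\), so they lift to one-parameter subgroups of \(\tilde C\) that commute with \(\Gamma\).
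\end{proof}

\begin{remark}
Suppose that the full conformal group of \(M\) is transitive and essential.
Its identity component is transitive.
If that component preserved a metric, the metric would be unique once scaled to unit volume, and the full group would preserve it.
So the theorem also lists the manifolds whose full conformal group is transitive and essential.
\end{remark}

\section{Holomorphic conformal structures}\label{sec:hol}

Over \(\CC\), define the models I, II and III\(_2\) by the same formulas, with null lines in place of null rays.

\begin{theorem}\label{thm:hol}
Suppose that a connected complex Lie group \(G\) acts effectively, holomorphically and transitively on a compact connected complex manifold \(M\) of dimension \(n\ge3\), preserving a holomorphic conformal structure.
Then one of the following holds, and each occurs.
\begin{enumerate}
\item The stabilizer is discrete, and the structure comes from an \(\Ad\)-invariant nondegenerate quadratic form on \(\fg\).
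\item \(M\) is a quadric, and \(\fg\) is \(\fso(n+2,\CC)\), or \(\fg_2\) with \(n=5\), or \(\fso(7,\CC)\) with \(n=6\).
\item \(M\) is the quotient of the complex model II by a cocompact lattice in \(\PGL(2,\CC)\), and \(\fg=\fsp(2k,\CC)\).
\item \(M\) is the quotient of the complex model III\(_2\) by a discrete cocompact subgroup of \(\CC^\times\), and \(\fg\) is \(\fsl(k,\CC)\) or \(\mathfrak{gl}(k,\CC)\).
\end{enumerate}
\end{theorem}
\begin{proof}
Now \(b\) is complex bilinear.
Take \(\fs\) to be a Levi subalgebra and \(\fa\) a Cartan subalgebra of it.
The orbit of \([b]\) is a compact complex submanifold of projective space, so is a projective variety.
By Borel's fixed point theorem, we can arrange that \(\fa+\fu+\fr\subset\fn\).
The \(\fsl_2\) argument of lemma~\ref{lem:fixed} is unchanged.
If \(\delta\) vanishes on \(\fa\), then \(\fn=\fg\).
So \(\fh\) is an ideal, hence zero, and \(\delta(x)b(x,x)=0\) forces \(\delta=0\).
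This is the first case.

Otherwise, lemmas~\ref{lem:unimodular}, \ref{lem:split}, \ref{lem:grading} and~\ref{lem:root} hold with the same proofs, and \eqref{eq:alt} holds for every simple ideal of \(\fs_0\).
Root spaces have complex dimension one, so only families I, II and III arise.
In family III, \(b([f,x],x)=0\) again gives \(Z\in\fh\).
The proofs of lemmas~\ref{lem:I}, \ref{lem:II} and~\ref{lem:III}, without their discussion of real forms, determine \(\fs\) and \(b|_\fs\), and give \(\fz=0\) in families I and II.

The cones over the complex models II and III\(_2\) retract to the manifolds of orthonormal 2-frames in \(\HH^k\) and in \(\CC^k\).
So these models are simply connected, as are the quadrics.
The subspaces \(V^0\) are as before, and every element of \(C\) is now conformal.
So the centralizers of I, II and III\(_2\) are \(1\), \(\PGL(2,\CC)\) and \(\CC^\times\).
Finish as in the proof of theorem~\ref{thm:main}.
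\end{proof}

\section{The table}

In table~\ref{table}, the last column lists the possible algebras \(\fz\).
In row IV, \(\fz=\fu(1)\) requires \(\Gamma\) to lie in the corresponding circle, and \(\fz=\fsp(1)\) requires \(\Gamma\subset\{\pm1\}\).
One manifold can occur in several rows, with different groups.

\begin{table}[ht]
\caption{The essential transitive conformal actions on compact manifolds of dimension at least three. The manifolds are the \(\tilde X/\Gamma\), with \(\Gamma\subset\tilde C\) discrete and cocompact.}\label{table}
\footnotesize
\begin{tabular}{@{}lllllll@{}}
\toprule
 & \(\fs\) & Range & \(X\) & Signature & \(\tilde C\) & \(\fz\)\\
\midrule
I\(_1\) & \(\fso(1,q+1)\) & \(q\ge3\) & \(S^q\) & \((0,q)\) & \(1\) & \(0\)\\
 & \(\fso(2,q+1)\) & \(q\ge2\) & \(S^1\times S^q\) & \((1,q)\) & \(\ZZ\) & \(0\)\\
 & \(\fso(p+1,q+1)\) & \(2\le p\le q\) & \(S^p\times S^q\) & \((p,q)\) & \(\pm1\) & \(0\)\\
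I\(_2\) & \(\fg_{2(2)}\) & & \(S^2\times S^3\) & \((2,3)\) & \(\pm1\) & \(0\)\\
I\(_3\) & \(\fso(3,4)\) & & \(S^3\times S^3\) & \((3,3)\) & \(\pm1\) & \(0\)\\
II & \(\fsp(4,\R)\) & & isotropic pairs & \((3,3)\) & \(\SL(2,\R)\times\ZZ\) & \(0\)\\
 & \(\fsp(2k,\R)\) & \(k\ge3\) & isotropic pairs & \((2k-1,2k-1)\) & \(\SL(2,\R)\) & \(0\)\\
III\(_1\) & \(\fsu(1,l)\) & \(l\ge2\) & \(S^1\times S^{2l-1}\) & \((1,2l-1)\) & \(\R\) & \(0,\R\)\\
 & \(\fsu(k,l)\) & \(2\le k\le l\) & \(S^{2k-1}\times S^{2l-1}\) & \((2k-1,2l-1)\) & \(\Un(1)\) & \(0,\fu(1)\)\\
III\(_2\) & \(\fsl(3,\R)\) & & null pairs \((x,\xi)\) & \((2,2)\) & \(\R\times\ZZ/4\) & \(0,\R\)\\
 & \(\fsl(k,\R)\) & \(k\ge4\) & null pairs \((x,\xi)\) & \((k-1,k-1)\) & \(\R^\times\) & \(0,\R\)\\
IV & \(\fsp(k,l)\) & \(1\le k\le l\) & \(S^{4k-1}\times S^{4l-1}\) & \((4k-1,4l-1)\) & \(\Symp(1)\) & \(0,\fu(1),\fsp(1)\)\\
V & \(\fso(1,8)\) & & \(S^7\times S^7\) & \((7,7)\) & \(\pm1\) & \(0\)\\
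\bottomrule
\end{tabular}
\end{table}

\end{document}
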